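\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\AH}{\mathcal{A}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title{Torsion Massey powers and a counterexample to Anick's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a simply connected finite complex of dimension $6$ whose loop space does not decompose, at any odd prime, as a product of spheres, loop spaces of spheres, and the torsion spaces of Cohen, Moore, and Neisendorfer. This disproves a conjecture of Anick. For almost all primes, there is still no decomposition if Anick spaces are allowed as factors. The obstruction can be phrased in terms of torsion Massey products in the chains on the loop space.
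\end{abstract}

\subjclass[2020]{55P35, 55S30, 55P60, 55Q15}

\keywords{Loop space decomposition, Massey product, torsion, Moore space, Bockstein}

\maketitle

\tableofcontents

\section*{Introduction}

A classical way to study the homotopy groups of a simply connected space $X$ is to localize at an odd prime $p$ and split $\Omega X$ as a product of simpler spaces. If $X$ is a wedge of spheres and Moore spaces $P^n(p^r)=S^{n-1}\cup_{p^r}e^n$, the theorems of Serre, Hilton--Milnor, and Cohen--Moore--Neisendorfer \cite{CMN79,CMN87} show that four families of factors suffice,
\begin{equation}\label{list}
S^{2m-1},\qquad \Omega S^{2m+1},\qquad S^{2m+1}\{p^r\},\qquad T^{2m+1}\{p^r\},\qquad m,r\geq 1.
\end{equation}
Here $S^{2m+1}\{p^r\}$ is the homotopy fiber of the degree $p^r$ map on $S^{2m+1}$, which is a retract of $\Omega P^{2m+2}(p^r)$, and $T^{2m+1}\{p^r\}$ is the indecomposable retract of $\Omega P^{2m+1}(p^r)$ containing the bottom cell.

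Anick conjectured in \cite{Ani92} that nothing else is needed at large primes: \emph{if $X$ is a simply connected finite complex then, for almost all $p$, $\Omega X$ is $p$-locally equivalent to a weak product of spaces in \eqref{list}.} McGibbon and Wilkerson had proved this for rationally elliptic complexes \cite{MW86}, where the first two families are enough. The last two cannot be avoided, since Anick \cite{Ani86} and Avramov \cite{Avr86} found finite complexes whose loop space homology has torsion at all primes. Anick established the decomposition for \emph{two-cones}, i.e.~cofibers of maps between finite wedges of simply connected spheres \cite{Ani89a}. More recently, Stanton and Vylegzhanin verified it for moment-angle complexes and many other polyhedral products \cite{SV25}. To our knowledge, the general case has remained open.

We show here that the conjecture is false. We construct an explicit complex
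\[X=\Big(\bigvee_{18}S^2\Big)\cup\Big(\bigcup_{105}e^4\Big)\cup\Big(\bigcup_{63}e^6\Big)\]
such that, for \emph{every} odd prime $p$, $\Omega X$ is not even a $p$-local retract of a weak product of spaces in \eqref{list} (Theorem \ref{main}). No counterexample has smaller dimension (Remark \ref{sharp}). There are also counterexamples among closed smooth manifolds (Example \ref{manifold}).

The obstruction can be phrased in terms of a construction of Muro \cite[\S6]{Mur21}. Over a ring like $\Z$, the chains which witness that a homology class is torsion can be multiplied, and this leads to secondary operations called torsion Massey products. Muro computes them from his derived universal Massey product and uses them to disprove formality. We iterate them in the chains on $\Omega X$. If $u$ has odd degree and $d(v)=pu$, we obtain \emph{torsion Massey powers}
\[\frac{d(v^k)}{p}=v^{k-1}u+v^{k-2}uv+\cdots+uv^{k-1}.\]
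For the generators of the loop space homology of a Moore space, none of them vanishes mod $p$. If instead the square is $2vu$ mod $p$, as it would be in a commutative algebra, then the $p$-th power is divisible by $p$. We prove that such a class $u$ is invisible to all spaces in \eqref{list}. The role played by $uv^{p-1}$ in the argument goes back to Browder's implications \cite{Bro61}.

For a fixed $p$ it is easy to force this behavior by attaching cells. The problem is to do it at all primes with finitely many cells. We produce each torsion class in one factor of a product of two complexes, and we make it homotopic to a class in the other factor. It then commutes with its own nullhomotopy. Three quadratic relations suffice to perform all these identifications at once. The translation of quadratic rings into complexes is a version of a technique of L\"ofwall--Roos and Anick--Gulliksen \cite{LR80,AG85}, and our source of torsion is of the same kind as in \cite{Ani86}.

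The homology that we find inside $H_*(\Omega X;\Fp)$ is that of an \emph{Anick space}, the total space of a fibration $S^{2m-1}\to T\to\Omega S^{2m+1}$ as in \cite{Ani93,GT10}. It is therefore tempting to repair the conjecture by adding these spaces to \eqref{list}. The same complex $X$ shows that this does not work (Theorem \ref{second}). We do not know whether some longer explicit list does. Our results do not contradict Moore's conjecture on homotopy exponents.

We first define torsion Massey powers (\S\ref{section:powers}) and turn them into an obstruction to decompositions (\S\ref{section:elementary}). After recalling how to encode a quadratic ring in a two-cone (\S\ref{section:rings}), we build the counterexample (\S\ref{section:counterexample}). Anick spaces are treated in \S\ref{section:anick}, which is the only place where a proof relies on Lie models.

In what follows, $p$ is an odd prime and ``almost all'' means all but finitely many. Loop spaces are Moore loop spaces, so $C_*(\Omega X)$ is a differential graded algebra. Retracts are taken in the homotopy category, and a weak product is the homotopy colimit of its finite subproducts. We write $\beta$ for the mod $p$ Bockstein, both in homology and in cohomology. Brackets denote graded commutators in algebras and Samelson products in $\pi_*(\Omega X)$. The latter are bilinear, graded antisymmetric, satisfy the graded Jacobi identity, and are sent to commutators by the Hurewicz map \cite[Chapter X]{Whi78}.

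\section{Torsion Massey powers}\label{section:powers}

In this section $C$ is a differential graded algebra over $\Z$ whose underlying groups are free, and $H_*(C;\Fp)=H_*(C\otimes\Fp)$. The Bockstein is a derivation of this algebra.

Let $a,b\in C$ be cycles whose classes are killed by $p$, and choose chains with $d(a')=pa$ and $d(b')=pb$. Then
\[a'b-(-1)^{\abs{a}}ab'\]
is a cycle. The classes obtained in this way form the \emph{torsion Massey product} $\langle a,b\rangle_p$ of \cite[\S6]{Mur21}, for the multiplication of $C$ and the scalars $p,-p$.

\begin{definition}\label{powers}
Let $v\in H_*(C;\Fp)$ have even degree and put $u=\beta v$. Choose a chain $\tilde v\in C$ representing $v$ and write $d(\tilde v)=p\tilde u$. For $k\geq 1$, the $k$-th \emph{torsion Massey power} $\mu_k(v)\in H_*(C)$ is the class of
\[\tilde u_k=\frac{d(\tilde v^k)}{p}=\sum_{i=0}^{k-1}\tilde v^{\,i}\,\tilde u\,\tilde v^{\,k-1-i}.\]
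We say that $v$ is \emph{abelian} if the mod $p$ reduction of $\mu_2(v)$ is $2vu$, i.e.~if $uv=vu$ in $H_*(C;\Fp)$.
\end{definition}

\begin{remark}
The class $\mu_k(v)$ is the integral Bockstein of $v^k$, so it does not depend on $\tilde v$. The name is justified by the formula $\tilde u_{k+1}=\tilde v\tilde u_k+\tilde u\tilde v^k$, which says that $\mu_{k+1}(v)\in\langle\mu_1(v),\mu_k(v)\rangle_p$.
\end{remark}

\begin{example}
The algebra $H_*(\Omega P^{2m+1}(p);\Fp)$ is free on a class $v$ of degree $2m$ and its Bockstein $u$. The reduction of $\mu_k(v)$ is a sum of $k$ different words, hence it is non-zero for all $k$.
\end{example}

Abelian classes behave differently at the $p$-th step.

\begin{lemma}\label{abelian}
If $v$ is abelian and $u=\beta v$ then $u^2=0$ and $\mu_k(v)$ reduces to $kuv^{k-1}$. In particular, $\mu_p(v)$ is divisible by $p$. Moreover, $\beta(uv^{p-1})=0$.
\end{lemma}

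\begin{proof}
We have $0=\beta(vu-uv)=2u^2$, and $p$ is odd. The $k$ summands of the reduction $\beta(v^k)$ of $\mu_k(v)$ are equal because $u$ and $v$ commute. Finally,
\[\beta(uv^{p-1})=-u\beta(v^{p-1})=-(p-1)u^2v^{p-2}=0.\qedhere\]
\end{proof}

\section{Elementary spaces}\label{section:elementary}

We now isolate the only property of the spaces in \eqref{list} that we need, and we show that it is incompatible with abelian classes. All spaces in this section are localized at $p$.

\begin{definition}
A connected space $Y$ with mod $p$ homology of finite type is \emph{elementary} if one of the following conditions holds:
\begin{enumerate}
\item The Bockstein vanishes on $H^*(Y;\Fp)$.
\item The complex $(\tilde H^*(Y;\Fp),\beta)$ is acyclic, and $x^p=0$ for all $x\in\tilde H^*(Y;\Fp)$.
\end{enumerate}
\end{definition}

Both conditions pass to retracts.

\begin{lemma}\label{elementary}
Let $K$ be a non-empty finite smash product of spheres $S^n$, $n\geq 1$, and Moore spaces $P^n(p^r)$, $n\geq 2$, $r\geq 1$. Then $\Omega\Sigma K$ is elementary. All spaces in \eqref{list} are elementary.
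\end{lemma}

\begin{proof}
By the Bott--Samelson theorem, $H_*(\Omega\Sigma K;\Fp)$ is the tensor algebra on $\tilde H_*(K;\Fp)$, with diagonal and Bockstein induced by those of $K$. If no smash factor is of the form $P^n(p)$ then $\beta=0$. Otherwise, $\tilde H_*(K;\Fp)$ and its positive tensor powers are $\beta$-acyclic by the K\"unneth formula.

Products of positive degree classes vanish in the mod $p$ cohomology of each smash factor, since $p$ is odd, hence also in that of $K$. The tensor algebra is therefore primitively generated, so $p$-th powers of positive degree elements vanish in its dual \cite[\S4]{MM65}.

Spheres are obviously elementary, and each of the other spaces in \eqref{list} is a retract of some $\Omega\Sigma K$.
\end{proof}

\begin{proposition}\label{invisible}
Let $X$ be simply connected and let $v\in H_{2m}(\Omega X;\Fp)$, $m\geq1$, be primitive and abelian. Any map $g\colon\Omega X\to Y$ with elementary target satisfies $g_*(\beta v)=0$.
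\end{proposition}

\begin{proof}
Put $u=\beta v$, which is also primitive, and assume that $g_*(u)\neq0$. Then $Y$ has a non-trivial Bockstein, so it satisfies (2). Choose $y\in H^{2m-1}(Y;\Fp)$ with $\langle g^*y,u\rangle=1$ and set $x=\beta y$, so that $\langle g^*x,v\rangle=\pm1$. Since $\beta(yx^{p-1})=x^p=0$, there is a class $z$ with $yx^{p-1}=\beta z$. By Lemma \ref{abelian},
\[\langle g^*(yx^{p-1}),uv^{p-1}\rangle=\pm\langle g^*z,\beta(uv^{p-1})\rangle=0.\]

We can also compute this number by evaluating $g^*y\otimes g^*x\otimes\cdots\otimes g^*x$ on the iterated diagonal of $uv^{p-1}$ with $p$ tensor factors. This diagonal is the sum over all ways of distributing the $p$ primitive letters of $uv^{p-1}$ among the $p$ factors. A summand contributes only if no factor is left empty and the first one receives $u$. There are $(p-1)!$ such summands, all equal to $u\otimes v\otimes\cdots\otimes v$ because $v$ has even degree. The result is $\pm(p-1)!\neq0$, a contradiction.
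\end{proof}

Notice that $g$ is not required to be an $H$-map.

\begin{corollary}\label{criterion}
If $H_*(\Omega X;\Fp)$ contains a primitive abelian class $v$ with $\beta v\neq0$ then $\Omega X$ is not a retract of a weak product of elementary spaces.
\end{corollary}

\begin{proof}
The primitives of a tensor product of connected coalgebras are the direct sum of the primitives of the factors. Hence, if $\Omega X$ is a retract of a weak product of connected spaces, the non-zero primitive $\beta v$ has non-zero image in some factor. This factor is not elementary, by Proposition \ref{invisible}.
\end{proof}

\section{Quadratic rings and two-cones}\label{section:rings}

In this section we transfer identities from a quadratic ring to the homotopy groups of a $4$-dimensional complex. Each generator is replaced with three spheres, compare \cite{LR80,AG85}.

Let $V$ be a finite set and let $\Z\langle V\rangle$ be the free ring on $V$, graded by word length. The subscript $+$ denotes the part of positive degree. Let $R\subset\Z\langle V\rangle$ be a finite set of elements of degree $2$, that we write as $r=\sum_{x,y\in V}r_{xy}xy$.

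\begin{definition}\label{two_cone}
Consider a wedge of $2$-spheres with three summands for each $x\in V$. Let $x^L,x^M,x^R$ be the corresponding classes in $\pi_1$ of its loop space. The two-cone $Y(V,R)$ is obtained from this wedge by attaching a $4$-cell along the adjoint of each of the following elements,
\begin{equation}\label{relations}
\begin{aligned}
&[x^L,y^R],&& x,y\in V,\\
&[x^L,y^M]-[x^M,y^R],&& x,y\in V,\\
&\textstyle\sum_{x,y}r_{xy}[x^L,y^M],&\qquad& r\in R.
\end{aligned}
\end{equation}
We define a degree-preserving additive map $\iota\colon\Z\langle V\rangle_+\to\pi_*(\Omega Y(V,R))$ by
\[\iota(x_1\cdots x_n)=[x_1^L,[x_2^L,\dots,[x_{n-1}^L,x_n^M]\dots]].\]
\end{definition}

\begin{lemma}\label{ideal}
The map $\iota$ vanishes on the two-sided ideal generated by $R$.
\end{lemma}

\begin{proof}
Let $b$ be a non-empty word and $x,y\in V$. By definition, $\iota(xb)=[x^L,\iota(b)]$. We claim that also $\iota(by)=[\iota(b),y^R]$. If $b$ is a letter, this is the second line of \eqref{relations}. If the claim holds for $b$ then
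\[\iota(xby)=[x^L,[\iota(b),y^R]]=[[x^L,\iota(b)],y^R]=[\iota(xb),y^R].\]
Here we use the Jacobi identity and the first line of \eqref{relations}. This proves the claim by induction. The kernel of $\iota$ is therefore a two-sided ideal, and it contains $R$ by the third line.
\end{proof}

\begin{remark}\label{matrices}
The expressions \eqref{relations} are modeled on the degree $1$ matrices
\begin{equation}\label{assignment}
x^L=\begin{pmatrix}x&0\\0&0\end{pmatrix},\qquad
x^M=\begin{pmatrix}0&x\\0&0\end{pmatrix},\qquad
x^R=\begin{pmatrix}0&0\\0&x\end{pmatrix}.
\end{equation}
For these, $[x^L,y^R]=0$, and both $[x^L,y^M]$ and $[x^M,y^R]$ have $xy$ in the upper right corner and zeros elsewhere. Hence all of \eqref{relations} vanish if the corner is taken modulo $R$. Moreover, the iterated commutator defining $\iota(b)$ has $b$ in that corner and zeros elsewhere.
\end{remark}

\section{The counterexample}\label{section:counterexample}

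We apply the previous construction to the alphabet
\[V=V'\sqcup V''\sqcup\{q\},\qquad V'=\{e,t,w\},\qquad V''=\{\bar t,\bar w\},\]
and to the set $R=R'\sqcup R''$, where
\[R'=\{we,\; ew,\; et-te-t^2\},\qquad R''=\{wt-\bar wq,\; qt-\bar tq,\; qw-\bar t\bar w\}.\]
The relations in $R'$ create torsion. Those in $R''$ let $q$ travel along a word and rewrite it in the alphabet $V''$.

\begin{definition}\label{X}
The two-cone $Y=Y(V,R)$ contains the subcomplex $Y'\vee W$, where $Y'=Y(V',R')$ and $W$ is the wedge of the three spheres labeled $\bar t^L,\bar w^L,\bar w^M$. We define
\[X=Y\cup_{Y'\vee W}(Y'\times W).\]
\end{definition}

The complex $Y$ has $18$ cells of dimension $2$ and $78$ of dimension $4$. For $Y'$ these numbers are $9$ and $21$. Hence $X$ has one vertex and $18$, $105$, and $63$ cells of dimensions $2$, $4$, and $6$, respectively.

We will need the graded rings
\[B=\Z\langle V\rangle/(xy,\,yx\mid x\in V',\,y\in V''),\qquad A=B/I,\]
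where $I$ is the ideal generated by $R$, and the following words of length $2p+3$,
\[z_p=wt^{2p+1}w,\qquad \bar z_p=\bar w\bar t^{\,2p+1}\bar w.\]

\begin{lemma}\label{words}
The following statements hold:
\begin{enumerate}
\item $2pz_p$ lies in the ideal of $\Z\langle V'\rangle$ generated by $R'$.
\item $z_p-\bar z_p$ lies in the ideal of $\Z\langle V\rangle$ generated by $R''$.
\item There is an additive map $\lambda\colon A_{2p+3}\to\Fp$ with $\lambda(z_p)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $R'$ we have $et^n-t^ne=nt^{n+1}$ by induction on $n$. Therefore $nwt^{n+1}w=wet^nw-wt^new=0$, and (1) is the case $n=2p$.

Modulo $R''$ we have $wt^{n+1}w=\bar wqt^nw=\bar w\bar t^{\,n}qw=\bar w\bar t^{\,n+1}\bar w$, which proves (2).

For (3), take the $\Fp$-vector space with basis $a$, $c$, and $b_i,\bar b_i$, $i\geq0$. Put $c_i=c$ if $i=2p+1$ and $c_i=0$ otherwise. Let the letters act by
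\begin{align*}
wa&=b_0,& tb_i&=b_{i+1},& wb_i&=c_i,& eb_i&=ib_{i+1},\\
\bar wa&=\bar b_0,& \bar t\,\bar b_i&=\bar b_{i+1},& \bar w\bar b_i&=c_i,& qb_i&=\bar b_{i+1},
\end{align*}
and by zero in all remaining cases. The letters of $V'$ take values in the span of the $b_i$ and $c$, which is killed by $V''$. The letters of $V''$ take values in the span of the $\bar b_i$ and $c$, which is killed by $V'$. So we have a $B$-module.

Let us check the relations in $R$. The word $ew$ acts trivially since $eb_0=ec=0$. The words $qw$ and $\bar t\bar w$ send $a$ to $\bar b_1$ and kill the other basis elements. The words in the four remaining relations kill all basis elements except possibly the $b_i$, and
\begin{gather*}
web_i=ic_{i+1}=0,\qquad (et-te)b_i=b_{i+2}=t^2b_i,\\
wtb_i=c_{i+1}=\bar wqb_i,\qquad qtb_i=\bar b_{i+2}=\bar tqb_i.
\end{gather*}
In the first equation we use that $c_{i+1}=0$ unless $i=2p$. Hence we have an $A$-module. Since $z_pa=c$, we can define $\lambda(z)$ as the coefficient of $c$ in $za$.
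\end{proof}

We must make sure that $\iota(z_p)$ survives in $X$. Recall that a CW-complex $K$ with one vertex and no $1$-cells has an \emph{Adams--Hilton model} \cite{AH56}. This is a quasi-isomorphism of differential graded algebras $\AH(K)\to C_*(\Omega K)$ whose source is free as a graded ring, with a generator of degree $n-1$ for each $n$-cell, $n\geq2$. The differential of a generator represents the Hurewicz image of the adjoint of the attaching map. Any model of a subcomplex extends to a model of $K$.

Let $E$ be the graded ring of upper triangular $2\times2$ matrices with diagonal entries in $B$ and upper right entry in $A$, equipped with the trivial differential.

\begin{lemma}\label{detect}
There is a morphism of differential graded algebras $\AH(X)\to E$ given by \eqref{assignment} on the generators of degree $1$.
\end{lemma}

\begin{proof}
By Remark \ref{matrices}, \eqref{assignment} defines morphisms $\AH(Y')\to E$ and $\AH(W)\to E$, the first of which kills the generators of degree $3$. Their images commute. Indeed, a matrix with entries in $V'$ and a matrix with entries in $V''$ multiply to zero in either order. We thus get a morphism $\AH(Y')\otimes\AH(W)\to E$.

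By the Eilenberg--Zilber theorem, $\AH(Y')\otimes\AH(W)$ is quasi-isomorphic as an algebra to $C_*(\Omega(Y'\times W))$. Since $\AH(Y'\times W)$ is cofibrant, this is realized by a quasi-isomorphism $\AH(Y'\times W)\to\AH(Y')\otimes\AH(W)$. It is the identity in degree $1$, where both algebras coincide with their homology. Composing, we obtain the desired morphism on $\AH(Y'\times W)$.

The complex $X$ is built from $Y'\times W$ by first adding some $2$-spheres and then attaching $4$-cells along elements of \eqref{relations}. We send the new generators of degree $1$ to the matrices \eqref{assignment} and those of degree $3$ to zero. This is compatible with differentials, again by Remark \ref{matrices}.
\end{proof}

\begin{proposition}\label{classes}
For each odd prime $p$ there is a primitive abelian class $v\in H_{2p+4}(\Omega X;\Fp)$ whose Bockstein $u=\beta v$ is the mod $p$ Hurewicz image of $2\iota(z_p)$. Moreover, $u\neq0$.
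\end{proposition}

\begin{proof}
By Lemmas \ref{ideal} and \ref{words} (1), the element $2\iota(z_p)\in\pi_{2p+3}(\Omega Y')$ is killed by $p$. It therefore extends to a map $P^{2p+4}(p)\to\Omega Y'$. Let $v$ and $u=\beta v$ be the images in $H_*(\Omega X;\Fp)$ of the top and bottom classes of this Moore space. They are primitive because it is a suspension.

By construction, $v$ comes from $H_*(\Omega Y';\Fp)$. By Lemmas \ref{ideal} and \ref{words} (2), $\iota(z_p)=\iota(\bar z_p)$ in $\pi_*(\Omega Y)$. The right hand side is an iterated Samelson product of $\bar t^L$, $\bar w^L$, and $\bar w^M$, so $u$ comes from $H_*(\Omega W;\Fp)$. The two tensor factors of
\[H_*(\Omega(Y'\times W);\Fp)\cong H_*(\Omega Y';\Fp)\otimes H_*(\Omega W;\Fp)\]
commute, and $Y'\times W\subset X$. Hence $uv=vu$, i.e.~$v$ is abelian.

Lemma \ref{detect} yields an algebra morphism $H_*(\Omega X;\Fp)\to E\otimes\Fp$. By Remark \ref{matrices}, the image of $u$ has $2z_p$ in the upper right corner. This element of $A\otimes\Fp$ is non-zero by Lemma \ref{words} (3).
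\end{proof}

\begin{theorem}\label{main}
Let $X$ be the simply connected finite complex in Definition \ref{X}. For every odd prime $p$, the localization of $\Omega X$ at $p$ is not a retract of a weak product of elementary spaces. In particular, it is not a weak product of spaces in \eqref{list}, and Anick's conjecture is false.
\end{theorem}

\begin{proof}
Combine Proposition \ref{classes}, Corollary \ref{criterion}, and Lemma \ref{elementary}.
\end{proof}

\begin{corollary}
There is no odd prime at which $\Sigma\Omega X$ is a wedge of spheres and Moore spaces.
\end{corollary}

\begin{proof}
Otherwise, the Hilton--Milnor theorem would express $\Omega\Sigma\Omega X$ as a weak product of spaces $\Omega\Sigma K$ like in Lemma \ref{elementary}. But $\Omega X$ is a retract of $\Omega\Sigma\Omega X$.
\end{proof}

\begin{remark}\label{sharp}
The dimension of $X$ is optimal. The minimal Quillen model of a simply connected finite complex of dimension $\leq5$ has generators in degrees $\leq4$. Since its differential is decomposable, the generators of degrees $1$ and $2$ are cycles and the differentials of the others only involve these. Such a complex is thus equivalent to a two-cone rationally, hence also at almost all primes, so it satisfies the conjecture by \cite{Ani89a}.
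\end{remark}

\begin{example}\label{manifold}
Embed a $6$-dimensional finite simplicial complex equivalent to $X$ in $\mathbb{R}^{13}$ and take the double of a smooth regular neighborhood. This is a simply connected closed smooth $13$-manifold which has $X$ as a retract. The conclusion of Theorem \ref{main} holds for it as well, and so does that of Theorem \ref{second} below.
\end{example}

\section{Anick spaces}\label{section:anick}

In this last section we show that the most natural enlargement of \eqref{list} is not enough to decompose $\Omega X$.

\begin{definition}
An \emph{Anick space} of type $(m,r)$, $m,r\geq1$, is the total space $T$ of a $p$-local fibration $S^{2m-1}\to T\to\Omega S^{2m+1}$ whose Euler class is $p^r$ times a generator.
\end{definition}

These spaces were constructed in \cite{Ani93} for $p\geq5$ and in \cite{GT10} for $p\geq3$. They should not be confused with $T^{2m+1}\{p^r\}$.

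\begin{remark}\label{anick_homology}
The cohomology of $\Omega S^{2m+1}$ is a divided power algebra. Hence, the Gysin sequence and the Leray--Hirsch theorem show the following:
\begin{enumerate}
\item $\tilde H_i(T;\Zp)$ is $\Zp/(p^rk)$ if $i=2mk-1$, $k\geq1$, and it vanishes otherwise.
\item For $k\geq0$, multiplication by a generator of $H^{2m-1}(T;\Fp)$ is an isomorphism $H^{2mk}(T;\Fp)\cong H^{2m(k+1)-1}(T;\Fp)$.
\end{enumerate}

From now on, $m=p+2$. Let $D$ be the complex of free $\Zp$-modules with basis $v_0,u_0$, in degrees $2m$ and $2m-1$, and with $d(v_0)=pu_0$. We write $\Sym$ for the free graded commutative algebra, regarded as a Hopf algebra with primitive generators. Then $\Sym(D)$ also satisfies (1), with $r=1$, and (2). Indeed, $d(v_0^k)=pk\,u_0v_0^{k-1}$, and $u_0\otimes v_0^k$ appears with coefficient $1$ in the diagonal of $u_0v_0^k$.
\end{remark}

In $\Sym(D)$, the torsion Massey power $\mu_{p^j}(v_0)$ is divisible by $p^j$ for all $j$, and this creates torsion of arbitrarily high order. We are going to compare $\Omega X$ with $\Sym(D)$ and see that only a bounded part of this torsion is attained.

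We use the following facts from rational homotopy theory. A finite CW-complex $K$ with one vertex and no $1$-cells has a cellular Lie model $L_K$. This is a differential graded Lie algebra over $\Q$, free on the cells, with the same properties with respect to attaching maps and subcomplexes as $\AH(K)$. The Lie model of a product is quasi-isomorphic to the product of the Lie models \cite[\S24]{FHT01}. Moreover, there is a quasi-isomorphism of algebras $\theta\colon UL_K\to C_*(\Omega K;\Q)$ from the enveloping algebra which is compatible with the Hurewicz map and commutes with the diagonals up to algebra homotopy \cite[\S26]{FHT01}, see also \cite{Ani89b}.

\begin{proposition}\label{comparison}
For almost all $p$, there is a morphism
\[\Phi\colon C_*(\Omega X;\Zp)\longrightarrow\Sym(D)\]
in the derived category of $\Zp$ with the following properties:
\begin{enumerate}
\item It induces a coalgebra morphism in mod $p$ homology.
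\item This morphism does not kill the class $u$ in Proposition \ref{classes}.
\item The image of $\tilde H_*(\Omega X;\Zp)$ under $\Phi$ is annihilated by $p^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with some constructions which do not depend on $p$. The ring $B$ is free as an abelian group, since its relations are monomial. Let $M$ be the mapping cone of the inclusion $I\subset B_+$. It is a complex of graded $B$-bimodules, free over $\Z$ and concentrated in positive degrees, and the projection $M\to A_+$ is a surjective quasi-isomorphism. Consider the differential graded Lie algebras
\[\mathfrak g=\begin{pmatrix}B_+&M\\0&B_+\end{pmatrix},\qquad E_+=\begin{pmatrix}B_+&A_+\\0&B_+\end{pmatrix},\]
with the commutator bracket. The map $\mathfrak g\to E_+$ is a surjective quasi-isomorphism which is bijective in degree $1$.

Let $L=L_X$. The proof of Lemma \ref{detect}, with $L_{Y'}\times L_W$ in place of $\AH(Y')\otimes\AH(W)$, produces a morphism $L\to E_+\otimes\Q$ given by \eqref{assignment} in degree $1$. As $L$ is cofibrant, it lifts to a morphism $\psi\colon L\to\mathfrak g\otimes\Q$.

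The differential of $L$, the maps $\psi$ and $\theta$, and the homotopy comparing the diagonals are determined by their values on finitely many generators. They are therefore defined over $\Z[1/N]$ for some $N$. Over this ring, $\theta$ lifts up to homotopy to a morphism $UL\to\AH(X)\otimes\Z[1/N]$. Both algebras are free on finitely many generators and have decomposable differentials. The lift is a rational quasi-isomorphism, so its linear part is invertible over $\Q$, and the lift becomes an isomorphism after enlarging $N$. Then $\theta$ is a quasi-isomorphism over $\Z[1/N]$. For the rest of the proof we fix a prime $p\geq7$ not dividing $N$, we work over $\Zp$, and we replace $C_*(\Omega X;\Zp)$ with $UL$.

The Lie algebra $\mathfrak g$ acts on $\Sym(M)$. The corner acts by multiplication, and the diagonal matrices act by the derivations which extend their commutator action on $M$. Via $\psi$, we get a chain map
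\[\phi\colon UL\longrightarrow\Sym(M),\qquad\phi(\xi)=\xi\cdot1.\]
It is a coalgebra morphism because both kinds of operators are coderivations.

Lift the composite of $\lambda$ with $B_{2p+3}\to A_{2p+3}$ to a linear map $\tilde\lambda\colon B_{2p+3}\to\Zp$. It takes $I_{2p+3}$ to $p\Zp$. Define a chain map $\pi\colon M\to D$ by sending $b\in B_{2p+3}$ to $\tilde\lambda(b)u_0$, the shifted copy of $i\in I_{2p+3}$ to $(\tilde\lambda(i)/p)v_0$, and all other word lengths to zero. We set
\[\Phi=\Sym(\pi)\phi.\]
Property (1) is clear. The class $u$ is represented by twice the iterated commutator defining $\iota(z_p)$. By Remark \ref{matrices}, $\phi$ takes it to $2z_p\in M$, so $\Phi$ takes it to $2u_0$ mod $p$. This proves (2).

We now turn to (3). Let $CM=M\oplus sM$ be the cone of the identity, with $d(sx)=x-s(dx)$. The action of $\mathfrak g$ extends to $\Sym(CM)$ by the same rules, and it preserves the subcomplexes
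\[F_j(M)=\bigoplus_{i\leq j}\Sym(M)\otimes\Sym^i(sM),\qquad F_0(M)=\Sym(M).\]
Let $h$ be the derivation of $\Sym(CM)$ with $h(x)=sx$ and $h(sx)=0$ for $x\in M$. Then $dh+hd$ is multiplication by $k$ on $\Sym^k(CM)$, and $h$ maps $F_{j-1}(M)$ to $F_j(M)$. In degrees $1,\dots,5$ we have $1\leq k\leq 5<p$. Hence any cycle of $F_{j-1}(M)$ in these degrees bounds in $F_j(M)$.

The algebra $UL$ is the tensor algebra on a free module $G=G_1\oplus G_3\oplus G_5$. The ground ring has the standard resolution $P=UL\otimes(\Zp\oplus sG)$ as a differential graded left $UL$-module. For $x\in G_n$, the differential of $1\otimes sx$ lies in $UL\otimes(\Zp\oplus sG_{<n})$ and has degree $n$. By the previous paragraph, we can successively choose images of a basis of $sG_{2j-1}$ in $F_j(M)$, for $j=1,2,3$, so as to extend $\phi$ to a morphism of differential graded modules $P\to F_3(M)$. Since $P$ has no homology in positive degrees, the composite $UL\to F_0(M)\subset F_3(M)$ vanishes on homology in those degrees.

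The complexes $F_j(M)$ are functorial in the complex $M$. Applying $\pi$, we deduce that the image in (3) lies in the kernel of $H_*(F_0(D))\to H_*(F_3(D))$. This kernel is a quotient of $H_{*+1}(F_3(D)/F_0(D))$. For $j\geq1$,
\[F_j(D)/F_{j-1}(D)\cong\Sym(D)\otimes\Sym^j(sD),\]
and $\Sym^j(sD)$ has basis $(su_0)^{j-1}sv_0$, $(su_0)^j$ and differential $\pm p$. Multiplication by $p$ is thus nullhomotopic on each of these quotients. Therefore $p^3$ annihilates the homology of $F_3(D)/F_0(D)$, and (3) follows.
\end{proof}

\begin{theorem}\label{second}
For almost all primes $p$, the localization of $\Omega X$ at $p$ is not a retract of a weak product of elementary spaces and Anick spaces.
\end{theorem}

\begin{proof}
Take $p$ as in Proposition \ref{comparison} and suppose that $\Omega X$ is a retract of such a weak product, with factors $Y_i$. Let $v_i$ and $u_i=\beta v_i$ be the images in $H_*(Y_i;\Fp)$ of the classes in Proposition \ref{classes}, and let $g_i\colon Y_i\to\Omega X$ be the restriction of the retraction. Since $u$ is primitive, $u=\sum_i(g_i)_*(u_i)$. By Proposition \ref{comparison} (2), there is an index $i$ such that
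\[\Psi=\Phi\,(g_i)_*\colon C_*(Y_i;\Zp)\longrightarrow\Sym(D)\]
does not kill $u_i$. In particular $u_i\neq0$, so $Y_i$ is an Anick space by Proposition \ref{invisible}.

By Remark \ref{anick_homology} (2), the odd degree primitives in the mod $p$ homology of an Anick space lie in the bottom degree. As $u_i$ has degree $2m-1$ and is a Bockstein, $Y_i$ has type $(m,1)$. The source and the target of $\Psi$ therefore have isomorphic homology groups.

We claim that $\Psi$ is a quasi-isomorphism. It is bijective on $H_{2m-1}(-;\Fp)$. Assume that it is bijective on $H_{2mk-1}(-;\Fp)$. It is then surjective on the finite cyclic groups $H_{2mk-1}(-;\Zp)$, hence bijective because they have the same order. By the universal coefficient theorem it is also bijective on $H_{2mk}(-;\Fp)$. Now, $\Psi$ is multiplicative in mod $p$ cohomology by Proposition \ref{comparison} (1). Remark \ref{anick_homology} (2) then shows that it is bijective on $H_{2m(k+1)-1}(-;\Fp)$. The claim follows by induction.

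Consequently, $\Phi$ is surjective on homology with coefficients in $\Zp$. But $\Sym(D)$ has a homology class of order $p^4$, in degree $2mp^3-1$. This contradicts Proposition \ref{comparison} (3).
\end{proof}

\end{document}
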